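\documentclass[a4paper,10pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cyc}{\equiv_{\rm cyc}}
\newcommand{\ov}{\overline}
\newcommand{\nm}[1]{\lVert #1\rVert^2}

\begin{document}

\title{Torelli theorem for flat tori and the Conway--Sloane conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
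Caporaso and Viviani proved that the Albanese torus of a metric graph is classified by a matroid with lengths, the 3-edge connected class of the graph. We extend this Torelli theorem to all flat tori. Namely, we show that two flat tori are isomorphic if and only if their weighted theta matroids are cyclically equivalent. This proves, in every dimension, the conjecture of Conway and Sloane that a lattice is determined by its vonorms. More generally, for every $N\geq 2$, every distance-preserving isomorphism between the groups of $N$-torsion points of two flat tori extends to an isomorphism of the tori. Finally, we deduce that the tropical theta constants embed the moduli space of flat tori with level structure.
\end{abstract}

\maketitle

\section{Introduction}

A Torelli theorem matches a geometric object with a polarized torus. For a finite graph $\Gamma$ the torus is the Albanese torus $\Alb(\Gamma)$ of M.~Kotani and T.~Sunada \cite{KS}. For a metric graph $(\Gamma,l)$ it is the flat torus $\Alb(\Gamma,l)$, which is the Jacobian of the corresponding tropical curve \cite{MZ}. L.~Caporaso and F.~Viviani proved in \cite[Thms.~3.1.1 and 4.1.10]{CV} that two such tori are isomorphic exactly when the graphs have the same 3-edge connected class. This class is a finite object: a set of edges, a family of subsets called cycles, and a length for each edge.

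The Jacobians of dimension $g\geq 2$ depend on $3g-3$ parameters, whereas arbitrary flat tori, that is, principally polarized tropical abelian varieties, depend on $\binom{g+1}{2}$. Nevertheless, the 3-edge connected class has a counterpart for every flat torus $T$. Take the squared distances from the origin to the points of order two. Up to a constant these are the \emph{vonorms} of J.~H.~Conway and N.~J.~A.~Sloane \cite{CS}, also known as tropical theta constants. Their Fourier coefficients, the \emph{conorms}, define a binary matroid $M(T)$ with real lengths, possibly negative; see Section~\ref{matroid}. L.~Chua, M.~Kummer and B.~Sturmfels \cite{CKS}, who call it the theta matroid, showed that for a Jacobian it gives back the cycles and the lengths of the graph. This leads to the following question.

\begin{prob}\label{p1}
Does the Torelli theorem hold for all flat tori? That is, does $M(T)$ determine $T$?
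\end{prob}

A positive answer is equivalent to the conjecture, made in 1992 in \cite[p.~58]{CS}, that the vonorms determine a lattice; see also \cite[Conj.~1]{DK}. In Theorem~\ref{main} we prove that the answer is positive in every dimension.

The conjecture was proved for $g\leq 3$ in \cite{CS}, for $g=4$ by F.~Vallentin \cite{Val}, and for $g=5$ by M.~Dutour Sikiri\'c and M.~Kummer \cite{DK}, who used the enumeration of iso-edge domains. In arbitrary dimension the known results concern the lattices of regular matroids. Y.~Su and D.~Wagner \cite{SW} proved the Torelli theorem for their lattices of flows, and the conjecture is verified in \cite{DK} when both lattices come from weighted regular matroids. Recently Y.~Mandelshtam \cite{Man} proved that these are exactly the lattices with nonnegative conorms, which settles Problem~\ref{p1} whenever all the lengths of $M(T)$ are positive. In a related direction, J.~Greene \cite{Gre} recovered a 2-edge connected graph, up to 2-isomorphism, from another finite set of minimal norms, the $d$-invariant of its flow lattice. To our knowledge Problem~\ref{p1} was open for every $g\geq 6$.

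Let us turn to points of higher order. The group $T[N]$ of $N$-torsion points of $T$ is a finite metric space, and one can ask for a more precise statement at every level.

\begin{prob}\label{p2}
For which $N$ does every distance-preserving group isomorphism $T[N]\to T'[N]$ extend to an isomorphism of flat tori $T\to T'$?
\end{prob}

Theorem~\ref{main} shows that this holds for all $N\geq 2$, and describes all the extensions. The case $N=2$, which contains Problem~\ref{p1}, is the hardest, because a shortest vector in a class modulo $2$ is known at best up to sign.

The proof in \cite{CV} rests on the fact that the Delaunay decomposition of a graph is cut out by hyperplanes, which fails for a general lattice. Our main tool is instead an induction on closed lattice polygons, ordered by the sum of the squared lengths of their sides. We try to carry each polygon from one lattice to the other, and we study a smallest polygon for which this is impossible. It has to be a quadrilateral of a very special kind, and a computation rules it out. Two of the operations that we perform on polygons come from earlier work. One is Selling's reduction step (see \cite{CS}). The other replaces three vectors by their four half-sums; it is used in \cite[Sect.~4]{Man} to obtain three-term relations when the conorms are nonnegative.

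In Section~\ref{graphs} we specialize to graphs and tropical curves, and recover the theorems of \cite{CV} in a stronger form. In the Appendix we show that the tropical theta constants of any level define a closed embedding of the corresponding moduli space.

\section{Preliminaries}

\subsection{Flat tori and their torsion points}

A \emph{lattice} is a free abelian group $\Lambda$ of finite rank $g$, with a positive definite scalar product $(\,,\,)$ on $\Lambda_\R=\Lambda\otimes\R$. We write $\nm{x}=(x,x)$. The associated \emph{flat torus} is $T=\Lambda_\R/\Lambda$ with the induced metric. An \emph{isomorphism} $T\to T'$ of flat tori is an isometric group isomorphism. It amounts to an isomorphism $\Lambda\to\Lambda'$ preserving the scalar products.

Let $N\geq 2$. We identify $\Lambda/N\Lambda$ with $T[N]$ by means of $x\mapsto x/N$, and denote by $\ov{x}$ the class of $x\in\Lambda$. For $u\in\Lambda/N\Lambda$ set
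$$
\mu_N(u):=\min\{\nm{x}:\ x\in u\}=N^2\operatorname{dist}_T(0,u)^2 .
$$
The numbers $\mu_2(u)$ are the \emph{vonorms} of $\Lambda$. Since the metric is translation invariant, a group isomorphism $\phi:T[N]\to T'[N]$ preserves distances if and only if $\mu'_N\circ\phi=\mu_N$.

\subsection{The theta matroid}\label{matroid}

Following \cite{CS}, the \emph{conorm} of a nonzero $\chi\in\Hom(\Lambda/2\Lambda,\Z/2\Z)$ is
$$
l_T(\chi):=-2^{1-g}\sum_{u\in\Lambda/2\Lambda}(-1)^{\chi(u)}\mu_2(u).
$$
By Fourier inversion and $\mu_2(0)=0$, the function $l_T$ is the unique function on nonzero characters such that
\begin{equation}\label{fourier}
\mu_2(u)=\sum_{\chi:\ \chi(u)=1}l_T(\chi)\qquad\text{for all } u\in\Lambda/2\Lambda .
\end{equation}
Put
$$
E(T):=\{\chi\neq 0:\ l_T(\chi)\neq 0\},\qquad Z(u):=\{\chi\in E(T):\ \chi(u)=1\}.
$$
The map $u\mapsto Z(u)$ takes sums to symmetric differences. It is injective by (\ref{fourier}), as $\mu_2(u)>0$ for $u\neq0$.

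\begin{defi}
A \emph{cycle} of $T$ is a set which is minimal among the nonempty sets $Z(u)$. The \emph{weighted theta matroid} $M(T)$ consists of the set $E(T)$, its cycles, and the length function $l_T:E(T)\to\R\smallsetminus\{0\}$.

We say that $M(T)$ and $M(T')$ are \emph{cyclically equivalent}, and write $M(T)\cyc M(T')$, if some bijection $E(T)\to E(T')$ preserves the lengths and induces a bijection between the cycles.
\end{defi}

This is the theta matroid of \cite[Def.~4.1]{CKS}, described by its cocircuits. The terminology is chosen to agree with that of \cite{CV} for metric graphs; see Proposition~\ref{jac}.

\begin{lemma}\label{cyc}
$M(T)\cyc M(T')$ if and only if there is a distance-preserving group isomorphism $T[2]\to T'[2]$.
\end{lemma}

\begin{proof}
Such an isomorphism identifies the vonorms, hence the conorms and the cycles. Conversely, let $\epsilon:E(T)\to E(T')$ be a cyclic equivalence. By induction on its cardinality, every $Z(u)$ is a disjoint union of cycles. So the sets $Z(u)$ form the group generated by the cycles under symmetric difference. Hence there is a group isomorphism $\phi:T[2]\to T'[2]$ with $Z(\phi(u))=\epsilon(Z(u))$, and (\ref{fourier}) gives $\mu_2'\circ\phi=\mu_2$.
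\end{proof}

\begin{example}
For the root lattice $D_4$, twelve nonzero classes modulo $2$ have vonorm $2$. The other three have vonorm $4$, and form with $0$ a subgroup $R$. The three nonzero characters vanishing on $R$ have conorm $-1/2$, and the remaining twelve have conorm $1/2$. So negative lengths do occur.
\end{example}

\subsection{Relevant vectors}

\begin{defi}
A nonzero vector $v\in\Lambda$ is \emph{relevant} if
\begin{equation}\label{rel}
(v,z)<\nm{z}\qquad\text{for all } z\in\Lambda\smallsetminus\{0,v\}.
\end{equation}
Equivalently, $(a,b)<0$ whenever $v=a+b$ with $a,b\in\Lambda$ nonzero.
\end{defi}

These are the facet vectors of the Voronoi cell, though we shall not need this fact. If $v$ is relevant, then so is $-v$.

\begin{lemma}\label{dec}
Every nonzero $x\in\Lambda$ is a sum $c_1+\dots+c_m$ of relevant vectors with $(c_h,c_k)\geq0$ for all $h,k$. For such a decomposition,
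$$
\sum_k\nm{c_k}\leq\nm{x}\qquad\text{and}\qquad (c_k,x)\geq\nm{c_k}\ \text{ for all } k.
$$
\end{lemma}

\begin{proof}
There are finitely many ways of writing $x$ as a sum of nonzero lattice vectors $c_k$ with $\sum\nm{c_k}\leq\nm{x}$. Among those with $\sum\nm{c_k}$ least, take one with the most terms. If $(c_h,c_k)<0$, then replacing $c_h,c_k$ by their sum (omitted if zero) lowers $\sum\nm{c_k}$. If $c_k$ is not relevant, then $c_k=a+b$ with $a,b\neq0$ and $(a,b)\geq0$; replacing $c_k$ by $a,b$ adds a term without raising $\sum\nm{c_k}$. Both are impossible. The two inequalities follow by expanding $x$.
\end{proof}

For $N=2$ the next lemma is classical; see \cite[Thm.~2]{CS} and \cite[Sect.~3]{Man}.

\begin{lemma}\label{class}
Let $N\geq2$.
\begin{enumerate}[(i)]
\item Let $v$ be relevant. If $N\geq 3$, then $v$ is the only shortest vector of $v+N\Lambda$. If $N=2$, the shortest vectors are $v$ and $-v$. In particular $\ov v\neq0$.
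\item A nonzero class $u\in\Lambda/N\Lambda$ contains a relevant vector if and only if
\begin{equation}\label{strict}
\mu_N(u)<\mu_N(s)+\mu_N(t)\qquad\text{whenever } u=s+t \text{ with } s,t\neq0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For nonzero $z\in\Lambda$, (\ref{rel}) gives
\begin{equation}\label{gap}
\nm{v-Nz}-\nm{v}=N\bigl(N\nm{z}-2(v,z)\bigr)\geq N(N-2)\nm{z},
\end{equation}
with equality only for $z=v$. This proves (i).

Let $v\in u$ be relevant, and let $u=s+t$ with $s,t\neq 0$. Take shortest vectors $a\in s$ and $b\in t$, and write $a+b=v-Nz$. We must show that $\nm{a}+\nm{b}>\nm{v}$. If $z=0$ this holds because $(a,b)<0$. Suppose $z\neq0$, and recall that
$$
2(\nm{a}+\nm{b})=\nm{a+b}+\nm{a-b}.
$$
If $N$ is even, both $a+b$ and $a-b$ lie in $v+2\Lambda$. They cannot both belong to $\{v,-v\}$, since $a,b\neq0$, and we conclude by (i). If $N$ is odd, both vectors $a-b\pm z$ lie in $v+2\Lambda$, so that $\nm{a-b}+\nm{z}\geq\nm{v}$. Moreover $\nm{a+b}\geq\nm{v}+3\nm{z}$ by (\ref{gap}). Adding these inequalities gives the claim.

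Conversely, assume (\ref{strict}) and let $v$ be a shortest vector of $u$. Suppose that $v=a+b$ with $a,b\neq0$ and $(a,b)\geq0$. Then $a$ and $b$ are shorter than $v$, so neither lies in $u$, and hence $\ov a,\ov b\neq0$. But $\mu_N(u)\geq\nm{a}+\nm{b}\geq\mu_N(\ov a)+\mu_N(\ov b)$, contradicting (\ref{strict}). So $v$ is relevant.
\end{proof}

\section{Torelli theorem for flat tori}

\subsection{Statement of the theorem}

The main result of the paper is the following.

\begin{thm}\label{main}
Let $T$ and $T'$ be flat tori. Then $T\cong T'$ if and only if $M(T)\cyc M(T')$.

More precisely, let $N\geq2$. A group isomorphism $\phi:T[N]\to T'[N]$ is the restriction of an isomorphism of flat tori $T\to T'$ if and only if it preserves distances. The extension is unique if $N\geq3$. If $N=2$, it is unique up to changing the sign on an orthogonal direct summand of $\Lambda$.
\end{thm}

The conjecture of Conway and Sloane is the case $N=2$ of the next statement.

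\begin{cor}\label{CSconj}
Let $N\geq 2$, and let $Q,Q'$ be positive definite real quadratic forms on $\Z^g$. Then $Q$ and $Q'$ have the same minimum on every coset of $N\Z^g$ if and only if $Q=Q'\circ h$ for some $h\in\GL_g(\Z)$ congruent to the identity modulo $N$.
\end{cor}

\begin{proof}
Apply the theorem to the identity of $\Z^g/N\Z^g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}: reductions and uniqueness.]
The first assertion follows from the second one for $N=2$, by Lemma~\ref{cyc}. The restriction of an isomorphism of flat tori obviously preserves distances.

Two extensions of $\phi$ differ by an isometry $\alpha$ of $\Lambda$ which is the identity modulo $N$. If $N\geq3$, then $\alpha$ fixes every relevant vector by Lemma~\ref{class}(i), so $\alpha$ is the identity by Lemma~\ref{dec}. If $N=2$, the same lemmas show that $\Lambda$ is generated by vectors with $\alpha(v)=\pm v$. Hence $\Lambda$ is the orthogonal direct sum of $\ker(\alpha-1)$ and $\ker(\alpha+1)$. Conversely, a change of sign on a direct summand is the identity modulo $2$.
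\end{proof}

It remains to prove that an extension exists. For the rest of this section we fix $N\geq2$ and a group isomorphism $\phi:\Lambda/N\Lambda\to\Lambda'/N\Lambda'$ with $\mu'_N\circ\phi=\mu_N$.

\subsection{Liftable sequences and minimal polygons}

\begin{defi}
A finite sequence $(x_1,\dots,x_n)$ in $\Lambda$ is \emph{liftable} if there are $y_1,\dots,y_n\in\Lambda'$ such that
$$
\ov{y_i}=\phi(\ov{x_i})\qquad\text{and}\qquad (y_i,y_j)=(x_i,x_j)\qquad\text{for all } i,j.
$$
We call $(y_1,\dots,y_n)$ a \emph{lift}. Liftable sequences in $\Lambda'$ are defined in the same way, using $\phi^{-1}$.
\end{defi}

\begin{remark}\label{span}
If $\sum a_ix_i=0$, then $\nm{\sum a_iy_i}=0$. So a lift extends to a homomorphism $f$ from the group generated by the $x_i$ to $\Lambda'$, which preserves scalar products and satisfies $\ov{f(x)}=\phi(\ov x)$. We call $f$ a lift as well. In particular, \emph{every sequence contained in the group generated by a liftable sequence is liftable}. We shall use this constantly.
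\end{remark}

\begin{remark}\label{prime}
Condition (\ref{strict}) is preserved by $\phi$. Hence, by Lemma~\ref{class}, for every relevant $v\in\Lambda$ there is a relevant $v'\in\phi(\ov v)$ with $\nm{v'}=\nm{v}$. The vectors of $\phi(\ov v)$ with this norm are the vectors $\varepsilon v'$, where $\varepsilon$ is an \emph{admissible sign}: this means $\varepsilon=\pm1$ if $N=2$, and $\varepsilon=1$ if $N\geq3$.

Consequently, for relevant $x_1,\dots,x_n\in\Lambda$ the following are equivalent:
\begin{enumerate}[(a)]
\item $(x_1,\dots,x_n)$ is liftable;
\item $\varepsilon_i\varepsilon_j(x'_i,x'_j)=(x_i,x_j)$ for all $i,j$, for some admissible signs $\varepsilon_i$;
\item $(x'_1,\dots,x'_n)$ is liftable.
\end{enumerate}
\end{remark}

\begin{defi}
A \emph{polygon} is a finite sequence of nonzero vectors, all in $\Lambda$ or all in $\Lambda'$, whose sum is zero. Its terms are its \emph{sides}, and its \emph{size} is the sum of their squared lengths. When a construction produces a zero side, that side is omitted.

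A polygon is \emph{minimal} if it is not liftable, has the least size among the non-liftable polygons of both lattices, and has the greatest number of sides among the non-liftable polygons of that size in both lattices.
\end{defi}

There are finitely many polygons of bounded size. So if some polygon is not liftable, then a minimal polygon exists. In the next two lemmas $P=(x_1,\dots,x_n)$ is a minimal polygon and $\sigma$ is its size. By symmetry we assume that $P$ lies in $\Lambda$.

\begin{lemma}\label{basic}
The following hold.
\begin{enumerate}[(i)]
\item No $n-1$ sides of $P$ form a liftable sequence.
\item Every $x_i$ is relevant.
\item If $(x_i,x_j)<0$, then the $n-2$ sides other than $x_i,x_j$ form a liftable sequence.
\item For distinct $i,j,k$ we have $\sum_{h\notin\{i,j,k\}}(x_k,x_h)\leq0$.
\item $n\geq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any $n-1$ sides generate the same group as $P$, whence (i).

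If $x_i=a+b$ with $a,b\neq0$ and $(a,b)\geq0$, replace $x_i$ by $a,b$. The new polygon has size at most $\sigma$ and $n+1$ sides, so it is liftable. Then $P$ is liftable, a contradiction. This proves (ii).

For (iii), replace $x_i,x_j$ by $x_i+x_j$. The size drops, so the new polygon is liftable.

For (iv), apply Selling's step: replace $x_i,x_j,x_k$ by $x_i+x_k,\ x_j+x_k,\ -x_k$. The new polygon generates the same group as $P$, so it is not liftable and its size is at least $\sigma$. That size is
$$
\sigma+2(x_k,x_i+x_j+x_k)=\sigma-2\sum_{h\notin\{i,j,k\}}(x_k,x_h).
$$

Now (v). A single relevant vector is liftable, so $n\geq3$ by (i) and (ii). Suppose $n=3$. The scalar products of three vectors with sum zero are determined by their norms. Since $P$ is not liftable, it follows that
\begin{equation}\label{open}
\varepsilon_1x'_1+\varepsilon_2x'_2+\varepsilon_3x'_3\neq0\qquad\text{for all admissible signs } \varepsilon_i.
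\end{equation}
On the other hand $x'_1+x'_2+x'_3=Nz$ with $z\in\Lambda'$, because $\phi$ is additive, and $z\neq0$ by (\ref{open}).

If $N\geq3$, then (\ref{rel}) gives $N\nm{z}=\sum_i(x'_i,z)\leq3\nm{z}$. Equality must hold, so $x'_1=x'_2=x'_3=z$. By Lemma~\ref{class}(i) we get $x_1=x_2=x_3$, which is absurd.

If $N=2$, consider the four vectors of $\Lambda'$
$$
w_0=z=\tfrac12(x'_1+x'_2+x'_3),\qquad w_i=x'_i-z\quad(i=1,2,3).
$$
They are of the form $\frac12(\pm x_1'\pm x_2'\pm x_3')$, so they are nonzero by (\ref{open}). Their sum is zero, and $\sum_j\nm{w_j}=\sum_i\nm{x'_i}=\sigma$. So they form a polygon of size $\sigma$ with more sides than $P$, which is therefore liftable. As $x'_i=w_0+w_i$, the sequence $(x'_1,x'_2,x'_3)$ is liftable. By Remark~\ref{prime} so is $P$, a contradiction.
\end{proof}

\begin{lemma}\label{pairs}
Any two sides of $P$ form a liftable sequence.
\end{lemma}

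\begin{proof}
We begin with a special case:
\begin{equation}\label{orth}
\text{if } (x_i,x_j)=0 \text{ and } 2(\nm{x_i}+\nm{x_j})\leq\sigma, \text{ then the pair } x_i,x_j \text{ is liftable.}
\end{equation}
This is clear if $(x'_i,x'_j)=0$. Otherwise choose $y=\pm x'_j$ with $(x'_i,y)<0$. The polygon $(x'_i,\,y,\,-x'_i-y)$ has size less than $\sigma$, so it is liftable, and (\ref{orth}) follows from Remark~\ref{prime}.

Suppose now that the pair $x_1,x_2$ is not liftable. By Lemma~\ref{basic}(iii) we have $(x_h,x_k)\geq0$ for all $h,k\geq3$. Then Lemma~\ref{basic}(iv), with $\{i,j\}=\{1,2\}$, shows that $x_3,\dots,x_n$ are pairwise orthogonal. Therefore
\begin{equation}\label{row}
(x_1,x_k)+(x_2,x_k)=-\nm{x_k}\qquad\text{for } k\geq3.
\end{equation}

Assume that $x_k=-x_1$ for some $k\geq3$. Then $(x_1,x_2)=0$ by (\ref{row}). Moreover $-x_2$ is the sum of the pairwise orthogonal vectors $x_h$ with $h\geq3$ and $h\neq k$, so that $\sigma=2(\nm{x_1}+\nm{x_2})$. This contradicts (\ref{orth}).

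So $-x_k\neq x_1$ for every $k\geq3$. By (\ref{rel}) we get $(x_1,-x_k)<\nm{x_k}$, and (\ref{row}) gives $(x_2,x_k)<0$. Hence, by Lemma~\ref{basic}(iii), deleting $x_2$ and any one of $x_3,\dots,x_n$ from $P$ leaves a liftable sequence. As $n\geq4$, each pair $x_1,x_k$ with $k\geq3$ is liftable. If $n\geq5$, so is each pair $x_h,x_k$ with $h,k\geq3$. If $n=4$, Lemma~\ref{basic}(iv) gives $(x_1,x_2)\leq0$, whence
$$
\nm{x_3}+\nm{x_4}=\nm{x_1+x_2}\leq\nm{x_1}+\nm{x_2},
$$
and the pair $x_3,x_4$ is liftable by (\ref{orth}).

Thus $x'_3,\dots,x'_n$ are pairwise orthogonal, and for every $k\geq3$ there is an admissible sign $\varepsilon_k$ with $(x'_1,\varepsilon_kx'_k)=(x_1,x_k)$. Then $(x'_1,\varepsilon_3x'_3,\dots,\varepsilon_nx'_n)$ is a lift of $(x_1,x_3,\dots,x_n)$, contradicting Lemma~\ref{basic}(i).
\end{proof}

\subsection{Proof of Theorem~\ref{main}: existence}

\begin{proof}
It suffices to show that every polygon is liftable. Indeed, a basis of $\Lambda$ together with the opposite of its sum is a polygon, so we obtain a lift $f:\Lambda\to\Lambda'$. In the same way we obtain a lift $f':\Lambda'\to\Lambda$. The map $f\circ f'$ is injective and preserves norms, so it permutes each of the finite sets $\{y\in\Lambda':\nm{y}\leq r\}$. Hence $f$ is surjective, and it is the required isomorphism.

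By contradiction, let $P=(x_1,\dots,x_n)$ be a minimal polygon, of size $\sigma$, lying in $\Lambda$. If $N\geq3$, Lemma~\ref{pairs} says that $(x'_i,x'_j)=(x_i,x_j)$ for all $i,j$. So $P$ is liftable, and we are done. From now on $N=2$. Lemma~\ref{pairs} now says that $(x'_i,x'_j)=\pm(x_i,x_j)$ for all $i,j$.

\medskip
\noindent{\bf Step 1.} \emph{Reduction to a quadrilateral.}
Let $G$ be the simple graph on $\{1,\dots,n\}$ in which distinct $i,j$ are adjacent if $(x_i,x_j)\neq0$. Call the edge $ij$ \emph{obtuse} if $(x_i,x_j)<0$, and give every edge the sign
$$
\tau(ij):=(x'_i,x'_j)/(x_i,x_j)\in\{1,-1\}.
$$
Call a cycle of $G$ \emph{twisted} if the product of the signs of its edges is $-1$. This does not depend on the choice of the $x'_i$.

By Remark~\ref{prime}, the sides indexed by a set $W$ form a liftable sequence if and only if there are signs $\varepsilon_i$ with $\tau(ij)=\varepsilon_i\varepsilon_j$ for all edges inside $W$. This holds if and only if $W$ contains no twisted cycle, as one sees by choosing the $\varepsilon_i$ along a spanning forest (this is Harary's criterion \cite{Har}). We claim that:
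\begin{enumerate}[(A)]
\item every vertex is avoided by some twisted cycle;
\item every twisted cycle contains at least one end of every obtuse edge;
\item every vertex lies on at least three obtuse edges.
\end{enumerate}
Properties (A) and (B) are parts (i) and (iii) of Lemma~\ref{basic}. For (C), fix $k$. Since $\sum_{h\neq k}(x_k,x_h)=-\nm{x_k}<0$, there is an obtuse edge $ki$. Suppose that there are at most two obtuse edges at $k$. Choose $j\notin\{i,k\}$ such that $(x_k,x_h)\geq0$ for all $h\notin\{i,j,k\}$. By Lemma~\ref{basic}(iv) all these products vanish, so $k$ has no neighbour outside $\{i,j\}$. A twisted cycle avoiding $i$, which exists by (A), must then avoid $k$ as well. This contradicts (B), and (C) is proved.

By Lemma~\ref{K4} below, $n=4$, all six edges are present and obtuse, and all four triangles are twisted. Set $p_{ij}:=-(x_i,x_j)>0$ for $i\neq j$. Choose $y_i=\pm x'_i$ so that $(y_1,y_j)>0$ for $j=2,3,4$. As the triangles through $1$ are twisted, we get
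\begin{equation}\label{gram}
(y_i,y_j)=p_{ij}\quad(i\neq j),\qquad \nm{y_i}=\nm{x_i}=\sum_{j\neq i}p_{ij}.
\end{equation}

\medskip
\noindent{\bf Step 2.} \emph{Cutting the quadrilateral along a diagonal.}
The vector $x_1+x_2=-x_3-x_4$ is nonzero, as its product with $x_3$ is negative. Decompose it as $c_1+\dots+c_m$ according to Lemma~\ref{dec}. We claim that
\begin{equation}\label{signs}
(c_k,x_1)>0\qquad\text{and}\qquad(c_k,x_3)<0\qquad\text{for all } k.
\end{equation}
We have $(c_k,x_1+x_2)\geq\nm{c_k}$, whereas $(x_2,x_1+x_2)<\nm{x_2}$. So $c_k\neq x_2$, and (\ref{rel}) gives $(c_k,x_2)<\nm{c_k}$. Hence $(c_k,x_1)>0$. The same argument, applied to $-x_3,-x_4$ in place of $x_1,x_2$, gives the second inequality.

Since $\sum\nm{c_k}\leq\nm{x_1+x_2}=\nm{x_3+x_4}$, the polygons
$$
(x_1,x_2,-c_1,\dots,-c_m)\qquad\text{and}\qquad(x_3,x_4,c_1,\dots,c_m)
$$
have sizes at most $\sigma-2p_{34}$ and $\sigma-2p_{12}$ respectively. So they have lifts $f_1$ and $f_2$. As $N=2$, the opposite of a lift is a lift, and we may assume that $f_1(x_1)=y_1$ and $f_2(x_3)=y_3$. Then (\ref{gram}) forces $f_1(x_2)=-y_2$ and $f_2(x_4)=-y_4$. Therefore
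$$
\sum_kf_1(c_k)=y_1-y_2,\qquad\sum_kf_2(c_k)=y_4-y_3 .
$$
Each $c_k$ is relevant, so $f_2(c_k)=\pm f_1(c_k)$. Let $K$ be the set of indices $k$ for which $f_1(c_k)=f_2(c_k)$, and denote this common value by $d_k$. Adding the two equalities above, we find
\begin{equation}\label{w}
w:=\sum_{k\in K}d_k=\tfrac12(y_1-y_2-y_3+y_4).
\end{equation}

\medskip
\noindent{\bf Step 3.} \emph{A smaller polygon in $\Lambda'$.}
From (\ref{gram}) and (\ref{w}) we compute
$$
(w,y_1)=(w,y_4)=p_{14},\qquad(w,y_2)=(w,y_3)=-p_{23}.
$$
Hence $\nm{w}=p_{14}+p_{23}=(w,y_1-y_3)$. In particular $w\neq0$, so $K$ is not empty. Also, $t:=y_1-y_3-w\in\Lambda'$ is orthogonal to $w$, so that
$$
\nm{t}+\nm{w}=\nm{y_1-y_3}=\nm{x_1+x_3}=\nm{x_2+x_4}.
$$
The $d_k$ have nonnegative scalar products with one another, so $\sum_{k\in K}\nm{d_k}\leq\nm{w}$. Consider the polygon of $\Lambda'$ with sides $-y_1$, $y_3$, $t$, and $d_k$ for $k\in K$. Its size is at most
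$$
\nm{x_1}+\nm{x_3}+\nm{x_2+x_4}=\sigma-2p_{24}<\sigma,
$$
so it is liftable.

Pick $k\in K$. Then $(y_1,y_3,d_k)$ is liftable, and by Remark~\ref{prime} a lift of it has the form $(\pm x_1,\pm x_3,\pm c_k)$. The product of the three mutual scalar products of three vectors is not affected by their signs. Thus
$$
(y_1,y_3)(y_1,d_k)(y_3,d_k)=(x_1,x_3)(x_1,c_k)(x_3,c_k).
$$
Now $(y_1,d_k)=(f_1(x_1),f_1(c_k))=(x_1,c_k)$ and $(y_3,d_k)=(f_2(x_3),f_2(c_k))=(x_3,c_k)$, and both are nonzero by (\ref{signs}). We conclude that $(y_1,y_3)=(x_1,x_3)$, that is, $p_{13}=-p_{13}$. This contradiction completes the proof.
\end{proof}

It remains to prove the combinatorial fact used in Step 1.

\begin{lemma}\label{K4}
Let $G$ be a nonempty finite simple graph with a sign on each edge, and with some edges designated as obtuse. Suppose that {\rm (A)}, {\rm (B)} and {\rm (C)} hold. Then $G$ is the complete graph on four vertices, all its edges are obtuse, and all its triangles are twisted.
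\end{lemma}

\begin{proof}
A chord splits a twisted cycle into two shorter cycles, one of which is twisted. Let $C$ be a shortest twisted cycle and $m$ its length; then $C$ has no chord. Let $J$ be the set of vertices not on $C$. It is nonempty, since by (A) some twisted cycle has fewer vertices than $G$.

Let $j\in J$. By (B), every obtuse edge at $j$ has its other end on $C$. So, by (C), $j$ has $r\geq3$ neighbours on $C$. They cut $C$ into $r$ arcs, and each arc forms a cycle with $j$. The product of the signs of these $r$ cycles is the sign of $C$, so one of them is twisted. Its length is at most $m-(r-1)+2$, and at least $m$ by the choice of $C$. Hence $r=3$, and the two other arcs are single edges. In other words:
\begin{itemize}
\item the neighbours of $j$ on $C$ are three consecutive vertices $a,b,c$;
\item the cycle $C_j$ obtained from $C$ by replacing $b$ with $j$ is twisted.
\end{itemize}
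By (C) the edges $ja,jb,jc$ are obtuse. As $j$ was arbitrary, every edge between $J$ and $C$ is obtuse.

Fix $j$, and $a,b,c$ as above. An edge from $b$ to $J\smallsetminus\{j\}$ would be obtuse and disjoint from $C_j$, against (B). Since $C$ has no chord, the neighbours of $b$ are exactly $a,c,j$. By (C) the edge $ab$ is obtuse.

Let $D$ be shortest among the twisted cycles avoiding $a$; it exists by (A), and it has no chord. By (B) it passes through $b$, so it contains the edges $bc$ and $bj$. As $c$ and $j$ are adjacent, $D$ is the triangle $bcj$. Therefore $m=3$. Then every vertex of $J$ is adjacent to all three vertices of $C$, in particular to $b$, and so $J=\{j\}$. Thus $G$ has four vertices. All six edges are present and obtuse by (C), and all four triangles are twisted by (A).
\end{proof}

\section{Torelli theorem for graphs and tropical curves}\label{graphs}

\subsection{The theta matroid of an Albanese torus}

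Let $(\Gamma,l)$ be a metric graph, that is, a finite graph with a function $l:E(\Gamma)\to\R_{>0}$. Fix an orientation. Then $\Alb(\Gamma,l)$ is the flat torus of the lattice $H_1(\Gamma,\Z)$, with
$$
\Bigl\lVert\sum_e a_ee\Bigr\rVert^2=\sum_e l(e)a_e^2 .
$$
For $l\equiv1$ it is $\Alb(\Gamma)$.

We recall some notions from \cite[Sects.~2.3 and 4.1]{CV}. Two non-separating edges lie in the same \emph{C1-set} if they belong to the same cycles. The graph $\Gamma^2$ is obtained from $\Gamma$ by contracting the separating edges. A graph $\Gamma^3$ is obtained from $\Gamma^2$ by contracting all but one edge of each C1-set $S$, and the remaining edge is given the length $l^3(S)=\sum_{e\in S}l(e)$. The contraction identifies the cycles of $\Gamma$ with those of $\Gamma^3$. The \emph{3-edge connected class} of $(\Gamma,l)$ is the class of $(\Gamma^3,l^3)$ up to bijections of edges preserving cycles and lengths.

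The following is essentially \cite[Thm.~4.2]{CKS}; we include the short proof.

\begin{prop}\label{jac}
$M(\Alb(\Gamma,l))$ is the set of edges of $\Gamma^3$, with the cycles of $\Gamma^3$ and the length function $l^3$.
\end{prop}

\begin{proof}
A class $u\in H_1(\Gamma,\Z)/2H_1(\Gamma,\Z)=H_1(\Gamma,\Z/2\Z)$ is a set of edges which is a disjoint union of cycles. Every representative of $u$ has odd coefficients on these edges. Orienting the cycles gives a representative with coefficients $\pm1$ on $u$ and $0$ elsewhere. Hence
$$
\mu_2(u)=\sum_{e:\ \chi_e(u)=1}l(e),
$$
where $\chi_e(u)\in\Z/2\Z$ is the coefficient of $e$ in $u$. The character $\chi_e$ vanishes if and only if $e$ is separating. Two non-separating edges give the same character if and only if they lie in the same C1-set. By the uniqueness in (\ref{fourier}), the characters with nonzero conorm correspond to the C1-sets, and their conorms are the numbers $l^3(S)$. The sets $Z(u)$ are then the disjoint unions of cycles of $\Gamma^3$, and the minimal nonempty ones are the cycles.
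\end{proof}

\subsection{Conclusions}

\begin{thm}\label{final}
Let $(\Gamma,l)$ be a metric graph, let $T$ be any flat torus, and let $N\geq2$. The following are equivalent:
\begin{enumerate}[(i)]
\item $T\cong\Alb(\Gamma,l)$;
\item there is a distance-preserving group isomorphism $T[N]\to\Alb(\Gamma,l)[N]$;
\item $M(T)$ is cyclically equivalent to $(\Gamma^3,l^3)$.
\end{enumerate}
\end{thm}

\begin{proof}
Combine Theorem~\ref{main} with Proposition~\ref{jac}.
\end{proof}

For $T=\Alb(\Gamma',l')$, the equivalence of (i) and (iii) is \cite[Thm.~4.1.10]{CV}. If moreover $l$ and $l'$ are identically $1$, then (iii) says that $\Gamma^2$ and $\Gamma'^2$ are cyclically equivalent, by \cite[Prop.~2.3.9]{CV}; this is \cite[Thm.~3.1.1]{CV}. For arbitrary $T$, the equivalence of (i) and (iii) also follows from \cite{Man}. Condition (ii) shows that the torsion points of any one level already determine the 3-edge connected class of a graph or of a tropical curve.

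\begin{example}
The list of distances from the origin does not suffice in Theorem~\ref{main}, even for Albanese tori. Let $\Gamma$ have one vertex and three loops of length $2$. Let $\Gamma'$ have two vertices joined by four edges, of lengths $1,1,1,3$. In both cases the vonorms are $0,2,2,2,4,4,4,6$. But the two lattices have determinants $8$ and $10$, so the tori are not isomorphic.
\end{example}

\begin{remark}
We do not determine which weighted binary matroids are of the form $M(T)$. When all the lengths are positive, they are exactly the simple regular ones, by \cite{Man}.
\end{remark}

\appendix

\section{Tropical theta map}

\subsection{}
Fix $g\geq1$ and $N\geq2$. Let $\Omega_g$ be the cone of positive definite quadratic forms on $\R^g$, and let $\GL_g(\Z;N)$ be the kernel of $\GL_g(\Z)\to\GL_g(\Z/N\Z)$. The quotient $A_g(N):=\Omega_g/\GL_g(\Z;N)$ is a moduli space of flat tori with level $N$ structure. Consider the map
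$$
\Theta_N:A_g(N)\longrightarrow\R_{>0}^{N^g-1},\qquad Q\longmapsto\Bigl(\min_{x\in u}Q(x)\Bigr)_{0\neq u\in\Z^g/N\Z^g}.
$$
For $N=2$ its coordinates are, up to the factor $-1/4$, the tropical theta constants of \cite{CKS} and \cite{DK}. It is shown in \cite{DK} that these are injective on each iso-edge domain. We can now prove a global statement.

\begin{thm}
The map $\Theta_N$ is a closed topological embedding.
\end{thm}

\begin{proof}
It is injective by Corollary~\ref{CSconj}. Each coordinate is a finite concave function on the open cone $\Omega_g$, hence is continuous. So it is enough to show that $\Theta_N$ is proper.

Suppose that all the coordinates of $\Theta_N(Q)$ lie in an interval $[a,b]$ with $a>0$. By Lemma~\ref{class}(i), every relevant vector $v$ satisfies $a\leq Q(v)\leq b$. By Lemma~\ref{dec}, it follows that $Q(x)\geq a$ for every nonzero $x\in\Z^g$, and that there are $g$ linearly independent relevant vectors. Hadamard's inequality then gives $\det Q\leq b^g$. By Mahler's compactness theorem \cite[Ch.~V]{Cas}, the forms with minimum at least $a$ and determinant at most $b^g$ form a relatively compact subset of $\Omega_g/\GL_g(\Z)$. Since $\GL_g(\Z;N)$ has finite index, the same holds in $A_g(N)$.
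\end{proof}

\end{document}
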